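\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Le}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newcommand{\De}{\Delta}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\proj}{\operatorname{proj}}

\begin{document}

\title{Quasi-isometric rigidity for hyperbolic and pseudomanifold buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasi-isometry between thick regular hyperbolic buildings with compact chambers, of any dimension at least two, is a bounded perturbation of an isomorphism. No group action is needed. The same holds for all thick regular buildings whose apartments are pseudomanifolds, with the necessary exception of those that have a tree factor. Mostow rigidity for these buildings is a consequence.
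\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Mostow's theorem, a closed hyperbolic manifold of dimension at least three is determined by its fundamental group. Some spaces have a stronger property: each of their quasi-isometries is at finite distance from an isometry. This holds for quaternionic hyperbolic spaces (\cite{P}), and for irreducible symmetric spaces and Euclidean buildings of higher rank (\cite{KL}, \cite{KW}). We establish it for hyperbolic buildings of every dimension, and for many buildings that are neither hyperbolic nor Euclidean.

Let $(W,S)$ be a Coxeter system with $S$ finite. \emph{All buildings in this paper are thick and regular}: for each $s\in S$ there is an integer $q_s\ge2$ such that every panel of type $s$ has $q_s+1$ chambers. A building is regarded as its set of chambers, with the gallery metric. Isomorphisms are allowed to relabel the types. The \emph{nerve} of $(W,S)$ is the simplicial complex formed by the subsets of $S$ that generate finite groups. A building has \emph{type PM} if this nerve is a pseudomanifold. This means that the maximal simplices have the same dimension, each simplex of codimension one lies in exactly two of them, and any two of them are joined by a chain in which consecutive terms share a face of codimension one. The term comes from \cite{CD}, but we do not require orientability.

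A building is \emph{hyperbolic} if $W$ is generated by the reflections in the facets of a Coxeter polytope in $\HH^n$, $n\ge 2$. Using this polytope as chamber gives a $\mathrm{CAT}(-1)$ realization (\cite{GP}). If the polytope is compact, the realization is quasi-isometric to the set of chambers and the nerve is a sphere. The \emph{Fuchsian} buildings are those with $n=2$ and compact chamber.

\begin{Th}\label{main}
Let $\De_1$, $\De_2$ be buildings of type PM, and suppose that no irreducible factor of $\De_1$ is a tree. Then every quasi-isometry $\De_1\to\De_2$ is at finite distance from a unique isomorphism. In particular, this holds for hyperbolic buildings with compact chambers, in all dimensions $n\ge2$.
\end{Th}

A regular tree has quasi-isometries that are far from all automorphisms, so the conclusion fails for every building $\De_1=\De_2$ with a tree factor. Applying the uniqueness statement to a coarsely equivariant quasi-isometry gives Mostow rigidity.

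\begin{Th}\label{mostow}
Let $\De_1$, $\De_2$ be as in Theorem \ref{main}. If a group $G$ acts on each of them by automorphisms, properly and cocompactly, then there is a $G$-equivariant isomorphism $\De_1\to\De_2$.
\end{Th}

For hyperbolic buildings there is a metric version, in which chambers of dimension at least three may have cusps. As in \cite{X1}, a polygon is \emph{normal} if some inscribed circle is tangent to all its sides.

\begin{Th}\label{hyp}
Let $X_1$, $X_2$ be the $\mathrm{CAT}(-1)$ realizations of two hyperbolic buildings. Suppose that both have chambers of finite volume and dimension at least three, or that both are Fuchsian with normal chambers. Then every quasi-isometry $X_1\to X_2$ is at finite distance from an isometry.
\end{Th}

Theorem \ref{main} also applies to graph products of finite groups of order at least three over flag pseudomanifolds that are not suspensions. These groups are the chamber sets of right-angled buildings. Hence two of them are quasi-isometric exactly when some isomorphism of the defining complexes preserves the orders of the vertex groups.

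For Fuchsian buildings, Theorem \ref{mostow} is due to M.~Bourdon \cite{Bo1} in the right-angled case and to X.~Xie \cite{X1} in general. Quasi-isometric rigidity was proved by M.~Bourdon and H.~Pajot \cite{BP} for right-angled Fuchsian buildings, and by X.~Xie \cite{X2}, using a theorem of B.~Kleiner, for Fuchsian buildings that admit cocompact lattices. These proofs rest on a metric that realizes the conformal dimension of the boundary (\cite{Bo1}, \cite{Bo2}). A.~Clais \cite{Cl} asked whether right-angled hyperbolic buildings of higher dimension are rigid, and proved the combinatorial Loewner property for examples in dimensions three and four. Theorem \ref{main} answers this question. It also removes the lattice hypothesis in dimension two. We make no use of the results on Fuchsian buildings. For Euclidean factors and for the splitting of products we rely on \cite{KW} and \cite{KKL}.

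We work with top dimensional cycles in place of the boundary. A \emph{cycle} of $\De$ is a set of chambers that meets each panel in an even number of elements. The cycles form an $\mathbb F_2$-vector space $\cZ(\De)$ under symmetric difference, written $+$. Apartments are cycles.

\begin{Def}
Let $f:\De_1\to\De_2$ be a quasi-isometry with quasi-inverse $\bar f$. A \emph{transfer} over $f$ is a linear bijection $T:\cZ(\De_1)\to\cZ(\De_2)$ such that, for some $D$ and all cycles $Z$,
\begin{equation}\label{loc}
y\in TZ\ \Rightarrow\ Z\cap B(\bar f(y),D)\ne\emptyset,\qquad
x\in Z\ \Rightarrow\ TZ\cap B(f(x),D)\ne\emptyset .
\end{equation}
\end{Def}

In type PM every quasi-isometry has a transfer (Lemma \ref{exist}). Call $W$ \emph{indefinite} if it is irreducible and neither finite nor affine. A \emph{graph isomorphism} of buildings is a bijection that preserves the gallery metric. Most of the paper is devoted to the next result, which makes no assumption on the nerves.

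\begin{Th}\label{transfer}
Let $\De_1$, $\De_2$ have indefinite Weyl groups. A quasi-isometry $f:\De_1\to\De_2$ that has a transfer is at finite distance from a unique graph isomorphism. The distance is bounded in terms of $D$, the quasi-isometry constants, and the types and parameters of the buildings.
\end{Th}

The proof has three steps. Let $q_w$ be the number of chambers at Weyl distance $w$ from a given chamber, let $h$ be the abscissa of convergence of $\sum_w q_w^{-t}$, and put $p=1+h$. A.~L\'opez Neumann \cite{L}, following ideas of M.~Gromov and J.~Dymara, showed that in the orientable PM case $p$ is the critical exponent for top dimensional $\ell^p$-homology, and hence a quasi-isometry invariant. Our starting point is to work at this exponent.

In the first step we take a random apartment $A$ through a base chamber, and let $u(y)$ be the probability that $y\in TA$. After normalization, $u$ is an $L^p$-bounded submartingale along a random gallery. It follows that, away from a negligible set, every $TA$ looks locally like an apartment.

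In the second step we pass to a limit far from the negligible set, a combinatorial analogue of the differentiation in \cite{P}. In the limit, $T$ sends the apartments that point in one direction to apartments. Thickness then forces it to preserve walls, and finally chambers.

Thus $T$ matches most chambers of $\De_1$ with chambers of $\De_2$. In the third step we deduce that the $\ell^{p+\epsilon}$-norm of $u$ is asymptotically as small as possible as $\epsilon\to0$. A single exceptional panel would increase this norm by a definite factor, so there is none.

Section \ref{pre} contains the background on buildings and constructs transfers. Section \ref{state} states three facts about indefinite Coxeter groups, whose proofs are postponed to Section \ref{proofs}. The three steps occupy Sections \ref{random}--\ref{indef}. Products are treated in Section \ref{prod}, and Theorem \ref{hyp} in Section \ref{cusp}.

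\section{Buildings}\label{pre}

This section fixes notation and relates quasi-isometries to cycles. The standard facts we quote can be found in \cite{AB} and \cite{D}.

\subsection{Roots and walls}

We write $|x-y|$ for gallery distance, $B(x,R)$ for closed balls, and $\ell$ for word length. If $x,x'\in W$ are adjacent, then $\alpha=\{w:|w-x|<|w-x'|\}$ is a \emph{root}. Its complement is the root $-\alpha$. The pair $\partial\alpha=\{\pm\alpha\}$ is a \emph{wall}, and its reflection is denoted by $r_\alpha$. The distance between two chambers is the number of walls separating them. The convex sets are the intersections of roots.

A wall \emph{cuts} a set if it separates two of its chambers. Two walls $\partial\alpha$, $\partial\beta$ \emph{cross} if all four sets $\pm\alpha\cap\pm\beta$ are nonempty. Distinct walls cross if and only if $r_\alpha r_\beta$ has finite order. We write $v\le w$ if $v$ lies on a minimal gallery from $1$ to $w$. A product in $W$ is \emph{reduced} if its length is the sum of the lengths of its factors. For $P\subset W$ put $\Int_RP=\{w:B(w,R)\subset P\}$, and call $P$ \emph{deep} if $\Int_RP\neq\emptyset$ for all $R$. We use the same language inside any apartment.

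\subsection{Apartments and isomorphisms}

Let $\De$ be a building with Weyl distance $\delta$. Adjacent chambers are understood to be distinct. A \emph{chart} is a map $\sigma$ from a subset of $W$ to $\De$ with $\delta(\sigma(v),\sigma(w))=v^{-1}w$. The \emph{apartments} are the images of the charts defined on all of $W$. We use the following facts.

\begin{itemize}
\item[(B1)] A gallery of reduced type $s_1\cdots s_k$ from $x$ to $y$ is minimal, and $\delta(x,y)=s_1\cdots s_k$. Hence a map $W\to\De$ preserving $s$-adjacency for every $s$ is a chart. Also $q_w=q_{s_1}\cdots q_{s_k}$ for $w=s_1\cdots s_k$.
\item[(B2)] Every chart extends to $W$, and apartments are convex.
\item[(B3)] A residue $\pi$ has a unique chamber $\proj_\pi c$ nearest to a given chamber $c$. It lies on a minimal gallery from $c$ to any chamber of $\pi$. The map $\delta(c,\cdot):\De\to W$ does not increase distances.
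\end{itemize}

\begin{Le}\label{three}
Let $x,x'$ be adjacent chambers of an apartment $A$, let $\pi$ be their common panel, and let $\alpha$ be the root of $A$ containing $x$ but not $x'$.
\begin{enumerate}
\item If an apartment $A'$ contains $x$ but not $x'$, then $A\cap A'\subset\alpha$.
\item For $x''\in\pi\setminus A$ there is an apartment $A'\supset\alpha\cup\{x''\}$. For every such $A'$ we have $A\cap A'=\alpha$, and $A+A'$ is an apartment.
\item For any chamber $c$, every apartment is a finite sum of apartments containing $c$.
\end{enumerate}
\end{Le}

\begin{proof}
Part (1) follows from convexity, since $x'$ lies on a minimal gallery from $x$ to any chamber of $-\alpha$.

Replacing $x'$ by $x''$ in $\alpha\cup\{x'\}$ preserves Weyl distances. So $A'$ exists by (B2), and $A\cap A'=\alpha$ by (1). Take charts $\sigma,\sigma'$ of $A,A'$ that agree on the root $\alpha_0=\sigma^{-1}(\alpha)$. The map equal to $\sigma\circ r_{\alpha_0}$ on $\alpha_0$ and to $\sigma'$ on $-\alpha_0$ is a chart by (B1), with image $A+A'$. This proves (2).

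Both $A'$ and $A+A'$ contain $x''$, and their sum is $A$. Thus the span of the apartments through a chamber does not change when we pass to an adjacent chamber. This proves (3).
\end{proof}

Panels are the maximal sets of pairwise adjacent chambers. So a graph isomorphism $\varphi:\De_1\to\De_2$ sends the $s$-panel of $x$ to the $\tau_x(s)$-panel of $\varphi(x)$, for some bijection $\tau_x:S_1\to S_2$.

\begin{Le}\label{types}
Each $\tau_x$ is an isomorphism of Coxeter systems. If $x,x'$ are $s$-adjacent, then $\tau_x(t)=\tau_{x'}(t)$ whenever the order $m_{st}$ of $st$ is finite. In type PM, every graph isomorphism is an isomorphism.
\end{Le}

\begin{proof}
Let $s\ne t$. Consider the chambers $z$ whose projections to the $s$-panel and to the $t$-panel of $x$ both differ from $x$. They exist if and only if $m_{st}<\infty$. In that case the nearest ones are at distance $m_{st}$, and they are the chambers opposite $x$ in its $\{s,t\}$-residue. This residue is the convex hull of $x$ and these chambers. So $\tau_x$ preserves the Coxeter matrix, and $\varphi$ preserves finite residues of rank two. The first two claims follow. In type PM, the automorphism $\tau_{x'}^{-1}\tau_x$ of the nerve fixes a maximal simplex pointwise, and is therefore trivial.
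\end{proof}

\subsection{Cycles}

The Davis realization $|\De|$ is the order complex of the poset of finite residues. It has bounded geometry and a $\mathrm{CAT}(0)$ metric, and it is quasi-isometric to $\De$.

\begin{Le}\label{exist}
Every quasi-isometry $f:\De_1\to\De_2$ between buildings of type PM has a transfer. Moreover $\dim|\De_1|=\dim|\De_2|$.
\end{Le}

\begin{proof}
All chains have coefficients in $\mathbb F_2$. Let $\De$ have type PM, and let $n=\dim|\De|$. Each chamber is realized in $|\De|$ as a cone over the barycentric subdivision of the nerve. As the nerve is a pseudomanifold, a locally finite $n$-cycle contains all or none of the $n$-simplices of such a cone. An $(n-1)$-simplex in the base of the cone lies in exactly one $n$-simplex for each chamber of a certain panel, and every panel occurs in this way. Hence $H_n^{lf}(|\De|)=\cZ(\De)\neq0$.

Both realizations are uniformly contractible. By induction over the skeleta, $f$ and $\bar f$ induce chain maps that send each simplex to a chain supported uniformly near its image. In the same way, both compositions are chain homotopic to the identity through homotopies of bounded displacement. These maps extend to locally finite chains and induce inverse isomorphisms on $H_*^{lf}$. So the dimensions agree. In the top dimension there are no boundaries, and we obtain inverse bijections of cycles satisfying \eqref{loc}.
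\end{proof}

\section{Roots and galleries in an apartment}\label{state}

In this section $W$ is indefinite, so $|S|\ge3$. The three propositions below are proved in Section \ref{proofs}.

\begin{Prop}\label{deep}
A nonempty intersection of fewer than $|S|$ roots is deep.
\end{Prop}

\begin{Prop}\label{sep}
There are roots $\alpha_i\supsetneq\alpha_{i+1}$ $(i\in\Z)$ such that $r_{\alpha_i}\alpha_{i+j}=-\alpha_{i-j}$ for all $i,j$, and no wall cuts both $-\alpha_i$ and $\alpha_{i+1}$.
\end{Prop}

Given the parameters $(q_s)$ of a building, put
$$G(t)=\sum_{w\in W}q_w^{-t},\qquad h=\inf\{t:G(t)<\infty\}.$$
Since $q_w\geq 2^{\ell(w)}$ and $W$ has exponential growth (\cite{H}), we have $0<h<\infty$. An \emph{ascending edge} is a pair $(w,ws)$ with $s\in S$ and $\ell(ws)>\ell(w)$. The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to positive multiplicative constants.

\begin{Prop}\label{flow}
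\emph{(1)} For $h<t\le h+1$ we have $G(t)\gtrsim1/(t-h)$. For each $w$ we also have $\sum_{v\ge w}q_v^{-t}\ge\kappa_wG(t)$, with $\kappa_w>0$ independent of $t$.

\emph{(2)} There is a function $\theta$ on ascending edges, with $\theta(w,ws)\asymp q_w^{-h}$, which is a unit flow from $1$ to infinity. That is, the total outflow $\theta(w)$ at $w$ equals the total inflow if $w\ne1$, and $\theta(1)=1$.
\end{Prop}

\begin{Cor}\label{parallel}
In a building of type $W$, an apartment $A'$ contained in a bounded neighborhood of an apartment $A$ equals $A$.
\end{Cor}

\begin{proof}
Suppose $A'$ lies in the $R$-neighborhood of $A$. In $W$, choose $v_-\in\Int_R(-\alpha_1)$ and $v_+\in\Int_R\alpha_4$. A minimal gallery between them has a chamber in $\alpha_2\setminus\alpha_3$. After a translation, this chamber is $1$.

Let $w_\pm\in B(v_\pm,R)$, and suppose a wall separates $1$ from both $w_-$ and $w_+$. Then it cuts $-\alpha_3$ and $\alpha_2$, so it cuts neither $\alpha_4$ nor $-\alpha_1$. Hence it separates $1$ from both $v_-$ and $v_+$, which is impossible. So the product $w_-^{-1}w_+$ is reduced.

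Given $x\in A'$, take $x_\pm\in A'$ with $\delta(x,x_\pm)=v_\pm$, and $y_\pm\in A$ within distance $R$ of $x_\pm$. Then $\delta(x,y_\pm)\in B(v_\pm,R)$. By (B1), $x$ lies on a minimal gallery from $y_-$ to $y_+$, so $x\in A$. Thus $A'\subset A$, and equality follows.
\end{proof}

We also need a form of the well-known description of inversion sets by conditions of rank two.

\begin{Le}\label{orient}
Let $\cO$ consist of one root from each wall, and suppose some chamber lies in all but finitely many members of $\cO$. If $\bigcap\cO=\emptyset$, then $\cO$ has two disjoint members, or three members with empty intersection whose reflections generate a finite group.
\end{Le}

\begin{proof}
We may assume that $1$ minimizes the number of members of $\cO$ that do not contain it. Then for every $s\in S$, the root $\alpha_s$ containing $1$ but not $s$ belongs to $\cO$. Choose $\beta\in\cO$ with $1\notin\beta$, and $w\in\beta$, so that $\ell(w)$ is as small as possible. Then $\ell(w)\ge2$. Take $s$ with $\ell(sw)<\ell(w)$. Neither $s$ nor $sw$ lies in $\beta$. So $s\beta$ contains $sw$ but not $1$, and $-s\beta\in\cO$ by minimality.

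In the geometric representation, the vector $\beta-s\beta$ is a multiple of $\alpha_s$. It is a negative multiple, since $w\in\beta\cap(-s\beta)\cap(-\alpha_s)$. Hence $\alpha_s\cap\beta\cap(-s\beta)=\emptyset$. If $sr_\beta$ has finite order, we are done. Otherwise $\partial\alpha_s$ and $\partial\beta$ do not cross. The chambers $1,s,w$ occupy three of the sets $\pm\alpha_s\cap\pm\beta$, so the fourth one, $\alpha_s\cap\beta$, is empty.
\end{proof}

\section{Random apartments}\label{random}

In this section we show that a transfer sends apartments to sets that look like apartments near most chambers.

\subsection{Random apartments and random galleries}

Fix a chamber $c$ of a building $\De$ with indefinite Weyl group. The \emph{gate} of a panel $\pi$ is $\proj_\pi c$. Put $a(x)=1/q_{\delta(c,x)}$ and $p=1+h$. The function $a$ changes by a bounded factor between adjacent chambers, and
\begin{equation}\label{series}
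\sum_{x\in\De}a(x)^{1+t}=G(t).
\end{equation}
The measure in the next lemma is built like the prouniform measures of \cite{BCL}.

\begin{Le}\label{measure}
There is a random apartment $A\ni c$ with $\PP(x\in A)=a(x)$ for all $x$. For each $R$ there is $\kappa>0$ such that, for every apartment $A_0\ni c$ and every $x\in A_0$,
$$\PP\big(A\cap B(x,R)=A_0\cap B(x,R)\big)\ge\kappa\, a(x).$$
\end{Le}

\begin{proof}
Let $K\subset W$ be finite and connected with $1\in K$. Let $\sigma$ be a chart on $K$ with $\sigma(1)=c$. Suppose $w\in K$ and $ws\notin K$, and let $\pi$ be the $s$-panel of $\sigma(w)$. If the wall between $w$ and $ws$ does not cut $K$, then each of the $q_s$ chambers of $\pi\setminus\{\sigma(w)\}$ extends $\sigma$ to $ws$. Otherwise some $v\in K$ lies on the side of $ws$. An extension then exists by (B2), and its value must be $\proj_\pi\sigma(v)$.

So the number of extensions does not depend on $\sigma$. The uniform measures on these finite sets of charts are therefore consistent, and they define a random chart on $W$. If $K$ is a minimal gallery from $1$ to $w$, there are $q_w$ charts, one for each $x$ with $\delta(c,x)=w$. Adding $B(w,R)$ to $K$ multiplies this number by a factor bounded in terms of $R$. Both claims follow.
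\end{proof}

Next define a random gallery $y_0=c,y_1,y_2,\dots$ as follows. If $\delta(c,y_k)=w$, choose an ascending edge $(w,ws)$ with probability $\theta(w,ws)/\theta(w)$. Let $\pi_k$ be the $s$-panel of $y_k$, and choose $y_{k+1}$ uniformly in $\pi_k\setminus\{y_k\}$. By induction, $\PP(y_k=y)=\theta(w)/q_w$ whenever $w=\delta(c,y)$ has length $k$. Hence, for $|y-c|=k$ and every panel $\pi$ with gate $y$,
\begin{equation}\label{law}
\PP(y_k=y)\asymp a(y)^p,\qquad \PP(\pi_k=\pi)\asymp a(y)^p .
\end{equation}

Call $N\subset\De$ \emph{negligible} if $\sum_{x\in N\cap B(c,n)}a(x)^p=o(n)$. Finite unions and bounded neighborhoods of negligible sets are negligible. By \eqref{law}, $\De$ itself is not.

\subsection{Bad panels}\label{badsec}

Let $\De_1,\De_2,f,T$ be as in Theorem \ref{transfer}. Choose any base chambers $c_i\in\De_i$, and write $a_i,G_i,h_i,p_i$ for the corresponding objects.

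A panel $\pi$ of $\De_2$ is \emph{good} if, for every apartment $A\ni c_1$, the set $TA\cap\pi$ is empty or consists of the gate of $\pi$ and one other chamber. Otherwise $\pi$ is \emph{bad}. Good and bad panels of $\De_1$ are defined in the same way, using $T^{-1}$ and the apartments through $c_2$. Let $N_i\subset\De_i$ be the union of the bad panels, and put $N=N_1\cup\bar f(N_2)$.

Let $A\ni c_1$ be the random apartment, and put $u(y)=\PP(y\in TA)$. By \eqref{loc},
\begin{equation}\label{compare}
u(y)\lesssim a_1(\bar f(y)),\qquad a_1(x)\le\sum_{y\in B(f(x),D)}u(y).
\end{equation}
For a panel $\pi$ of $\De_2$ with gate $z$, define
$$\varepsilon(\pi)=\sum_{y\in\pi\setminus\{z\}}u(y)-u(z)=\EE\big[\#(TA\cap\pi)-2\cdot\mathbf 1_{z\in TA}\big].$$
Since $TA$ is a cycle, the integrand is a nonnegative integer. If $\pi$ is bad, the integrand is positive for some apartment $A_0\ni c_1$. By \eqref{loc}, $A_0$ has a chamber $x$ at bounded distance from $\bar f(\pi)$. By \eqref{loc} and linearity, $TA\cap\pi$ depends only on $A\cap B(x,R)$, for a uniform $R$. So Lemma \ref{measure} gives
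\begin{equation}\label{gap}
\varepsilon(\pi)\gtrsim a_1(\bar f(y))\qquad\text{if $\pi$ is bad and } y\in\pi .
\end{equation}

\begin{Prop}\label{few}
We have $h_1=h_2$, and $N$ is negligible.
\end{Prop}

\begin{proof}
Let $(y_k)$ be the random gallery in $\De_2$, and put $M_k=u(y_k)/a_2(y_k)$. Then
\begin{equation}\label{sub}
\EE[M_{k+1}\mid y_0,\dots,y_k,\pi_k]=M_k+\frac{\varepsilon(\pi_k)}{a_2(y_k)} .
\end{equation}
So $(M_k)$ is a nonnegative submartingale, and it is not identically zero. By \eqref{law}, the nondecreasing sequence $\EE M_k^{p_2}$ is comparable to $\sum_{|y-c_2|=k}u(y)^{p_2}$. Thus $\sum_yu(y)^{p_2}=\infty$. By \eqref{compare} and \eqref{series} we get $G_1(h_2)=\infty$, so $h_2\le h_1$. By symmetry $h_1=h_2$. Write $h$ and $p$ for the common values.

By \eqref{compare}, and by \eqref{law} in $\De_1$, we have
$$\sum_{k\le n}\EE M_k^p\asymp\sum_{y\in B(c_2,n)}u(y)^p\lesssim n\qquad(n\geq1).$$
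As the terms on the left are nondecreasing, $\sup_k\EE M_k^p<\infty$. Jensen's inequality, \eqref{sub} and \eqref{law} give
$$\EE M_{k+1}^p-\EE M_k^p\ \ge\ \EE\Big(\frac{\varepsilon(\pi_k)}{a_2(y_k)}\Big)^p\ \asymp\ \sum_\pi\varepsilon(\pi)^p,$$
where $\pi$ runs over the panels with gate at distance $k$ from $c_2$. Summing over $k$ and using \eqref{gap}, we obtain
$$\sum_{y\in N_2}a_1(\bar f(y))^p<\infty .$$
In particular $\bar f(N_2)$ is negligible.

Let $E$ be the $D$-neighborhood of $f(N_1)$. The same argument for $T^{-1}$ shows that $\sum_{y\in E}a_2(y)^p<\infty$, so $\PP(y_k\in E)\to0$. Since $p>1$, Doob's inequality gives $\sup_kM_k\in L^p$. Therefore $\EE[M_k^p\mathbf 1_{y_k\in E}]\to0$. The second inequality in \eqref{compare} now yields, for a constant $C$,
$$\sum_{x\in N_1\cap B(c_1,n)}a_1(x)^p\lesssim\sum_{y\in E\cap B(c_2,Cn)}u(y)^p\asymp\sum_{k\le Cn}\EE[M_k^p\mathbf 1_{y_k\in E}]=o(n).$$
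So $N_1$ is negligible too.
\end{proof}

\section{Criterion for an isomorphism}\label{crit}

In this section we show that a transfer which preserves enough apartments comes from a graph isomorphism.

\subsection{Fans}

\begin{Def}
A \emph{fan} in $\De$ is a family $\cA$ of apartments covering $\De$, together with a chamber in each panel, called its gate, such that the following holds whenever $A\in\cA$ meets a panel $\pi$.
\begin{itemize}
\item[(F1)] $A$ contains the gate of $\pi$.
\item[(F2)] Let $\alpha$ be the root of $A$ that contains the gate but not the other chamber of $A\cap\pi$. For each $x\in\pi\setminus A$, some member of $\cA$ contains $\alpha\cup\{x\}$.
\end{itemize}
\end{Def}

The apartments through a chamber $c$ form a fan with gates $\proj_\pi c$, by (B2), (B3) and Lemma \ref{three}. Other fans arise when $c$ tends to infinity; compare the compactification in \cite{CL}.

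Call a root $\alpha$ of $A\in\cA$ \emph{inward} if $\alpha=A\cap A'$ for some $A'\in\cA$. Each wall of $A$ has an inward root, by (F2) and thickness. It has only one, since by (F1) an inward root contains the gates along its wall. It follows that no two distinct chambers lie in exactly the same members of $\cA$.

\begin{Le}\label{chain}
Let $A,A'\in\cA$, $o\in A\cap A'$ and $R>0$. There are $A_0=A,A_1,\dots,A_k\in\cA$, all containing $A\cap A'$, such that each $A_i\cap A_{i+1}$ is a root and $A_k\cap B(o,R)=A'\cap B(o,R)$.
\end{Le}

\begin{proof}
Suppose $A_i$ has been constructed and does not contain $A'\cap B(o,R)$. Then there are adjacent chambers $x\in A_i$ and $x'\notin A_i$ in $A'\cap B(o,R)$. By (F1), $x$ is the gate of their panel. Apply (F2) to $A_i$ and $x'$ to get $A_{i+1}$. By Lemma \ref{three}, $A_i\cap A_{i+1}$ is a root containing $A_i\cap A'$. Each step gains a chamber of the finite set $A'\cap B(o,R)$, so the process stops.
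\end{proof}

\begin{Prop}\label{fan}
Let $\De_1,\De_2$ have indefinite Weyl groups, let $f:\De_1\to\De_2$ be a quasi-isometry, and let $\cA_i$ be a fan in $\De_i$. Let $T$ be a linear bijection between subspaces of $\cZ(\De_1)$ and $\cZ(\De_2)$ that satisfies \eqref{loc} and maps $\cA_1$ onto $\cA_2$. Then there is a graph isomorphism $\varphi$, at uniformly bounded distance from $f$, with $TA=\varphi(A)$ for all $A\in\cA_1$.
\end{Prop}

Here ``uniformly'' refers to the data listed in Theorem \ref{transfer}. The proof takes up the rest of this section. The hypotheses are symmetric, so whatever we prove for $T$ also holds for $T^{-1}$.

\subsection{The image of a root}

For $A\in\cA_1$, use \eqref{loc} to choose maps $f_A:A\to TA$ and $\bar f_A:TA\to A$ within distance $D$ of $f$ and $\bar f$. They are quasi-inverse quasi-isometries with uniform constants. If $A,A'\in\cA_1$ and $x\in\Int_{R'}(A\cap A')$, then $A+A'$ misses $B(x,R')$. So by \eqref{loc}, for each $R$ there is a uniform $R'$ such that
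\begin{equation}\label{core}
f_A\big(\Int_{R'}(A\cap A')\big)\subset\Int_R(TA\cap TA').
\end{equation}

\begin{Le}\label{contain}
Let $A,A',A''\in\cA_1$. If $\alpha=A\cap A'$ is a root and $TA''\supset TA\cap TA'$, then $A''\supset\alpha$.
\end{Le}

\begin{proof}
Let $R'$ be large and $x\in\Int_{R'}\alpha$. By \eqref{core}, $TA+TA''$ misses $B(f(x),D)$, so $x\in A''$. Thus the convex set $A\cap A''$ contains $\Int_{R'}\alpha$. If $\beta$ is a root of $A$ containing $A\cap A''$, then $\alpha\cap(-\beta)$ is not deep. By Proposition \ref{deep} it is empty. Hence $\alpha\subset A\cap A''$.
\end{proof}

\begin{Le}\label{root}
If $A,A'\in\cA_1$ and $\alpha=A\cap A'$ is a root, then $TA\cap TA'$ is a root.
\end{Le}

\begin{proof}
Pick $x'\in A'\setminus\alpha$ adjacent to a chamber of $\alpha$. By \eqref{core}, $TA\cap TA'\neq\emptyset$. Lemma \ref{chain}, applied in $\cA_2$, gives apartments $TA_0=TA,\dots,TA_k$ containing $TA\cap TA'$ such that consecutive ones meet in roots and $TA_k$ agrees with $TA'$ on $B(f(x'),D)$. Every $A_i$ contains $\alpha$ by Lemma \ref{contain}. Also $x'\notin A_0$, while $x'\in A_k$ by \eqref{loc}.

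Choose $i$ with $x'\in A_{i+1}\setminus A_i$. By Lemma \ref{three}(1), $A_i\cap A_{i+1}=\alpha$, and this set lies in both $A$ and $A'$. Lemma \ref{contain} for $T^{-1}$ shows that $TA$ and $TA'$ both contain the root $TA_i\cap TA_{i+1}$. So $TA\cap TA'$ equals this root.
\end{proof}

Fix $A\in\cA_1$. For an inward root $\alpha=A\cap A'$, put $\alpha^*=TA\cap TA'$ and $(-\alpha)^*=-\alpha^*$. By Lemma \ref{contain} for $T^{-1}$, this does not depend on $A'$. By symmetry, $\alpha\mapsto\alpha^*$ is a bijection from the roots of $A$ to the roots of $TA$.

\begin{Le}\label{close}
For each $R$ there is a uniform $R'$ such that $f_A(\Int_{R'}\alpha)\subset\Int_R\alpha^*$ for all roots $\alpha$ of $A$. Hence an intersection of roots of $A$ is deep if and only if the intersection of the corresponding roots of $TA$ is deep.
\end{Le}

\begin{proof}
For inward roots this is \eqref{core}. Suppose $-\alpha$ is inward. By \eqref{core} for $T^{-1}$, there is a uniform $R_0$ with $\bar f_A(\Int_{R_0}(-\alpha^*))\subset-\alpha$. Every chamber of a root is uniformly close to the $R_0$-interior of that root, because roots are deep and the Weyl group has finitely many orbits of edges. So if $f_A(x)$ is within distance $R$ of $-\alpha^*$, then $x$ is within a uniform distance of $-\alpha$. This proves the first claim. The second follows from it and its analogue for $T^{-1}$.
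\end{proof}

By Proposition \ref{deep}, it follows that $*$ preserves disjointness of roots and crossing of walls.

\subsection{The triangle case}

Proposition \ref{deep} does not apply to three roots when $|S|=3$. The next lemma takes its place.

\begin{Le}\label{triangle}
Suppose $W_1$, $W_2$ are reflection groups of compact triangles in $\HH^2$. Then $r_\alpha\mapsto r_{\alpha^*}$ extends to an isomorphism $W_1\to W_2$.
\end{Le}

\begin{proof}
Identify the circles at infinity of $A$ and $TA$ by the boundary map of $f_A$. By Lemma \ref{close}, $\alpha$ and $\alpha^*$ have the same arc at infinity. So $W_1$ and $W_2$ act faithfully on one circle and permute the same walls, viewed as pairs of points. Distinct walls have distinct ends, and the ends are dense. Fix a wall $M$, with reflections $r\in W_1$ and $r'\in W_2$. It suffices to show that $r'r$ fixes all ends of walls.

Let $\mathcal K$ be the set of walls crossing $M$. It consists of finitely many orbits under a translation along $M$. Number its members by the order of their ends on each of the two arcs bounded by $M$, going toward the same end of $M$. This gives bijections $i,j:\mathcal K\to\Z$. The translation shifts both by the number of its orbits, so $e=i-j$ is bounded.

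Both $r$ and $r'$ fix the ends of $M$ and exchange the two arcs. After adding a constant to $j$, we therefore have $j(rK)=i(K)$ and $j(r'K)=i(K)+k$ for some integer $k$ and all $K\in\mathcal K$. As $r$ and $r'$ are involutions, this gives $e(rK)=-e(K)$ and $e(r'K)=-e(K)-2k$. Thus $e(r'rK)=e(K)-2k$. Since $e$ is bounded, $k=0$. So $r'r$ fixes the ends of $M$ and of every $K\in\mathcal K$.

If $r'r$ fixes the ends of two crossing walls, then it preserves the numberings along either of them, and so fixes the ends of all walls crossing either of them. The union of the walls is connected, so $r'r$ fixes all ends.
\end{proof}

\subsection{The image of a chamber}

\begin{Le}\label{phiA}
For each $A\in\cA_1$ there is a graph isomorphism $\varphi_A:A\to TA$, uniformly close to $f$, with $\varphi_A(\alpha)=\alpha^*$ for all roots $\alpha$.
\end{Le}

\begin{proof}
For $x\in A$ let $\cO_x=\{\alpha^*:x\in\alpha\}$. By Lemma \ref{close}, $f_A(x)$ lies in all but a uniformly bounded number of members of $\cO_x$. We claim that $\bigcap\cO_x\neq\emptyset$. Granting this, the intersection is a single chamber $\varphi_A(x)$, uniformly close to $f_A(x)$. The map $\varphi_A$ preserves the number of separating walls, and the claim for $T^{-1}$ provides its inverse.

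Suppose the claim fails. No two members of $\cO_x$ are disjoint. By Lemma \ref{orient}, there are roots $\alpha,\beta,\gamma$ containing $x$ such that $\alpha^*\cap\beta^*\cap\gamma^*=\emptyset$ and $\langle r_{\alpha^*},r_{\beta^*},r_{\gamma^*}\rangle$ is finite. The walls of $\alpha,\beta,\gamma$ cross pairwise, and $\alpha\cap\beta\cap\gamma$ is nonempty but not deep. By Proposition \ref{deep}, $|S_1|=3$.

This proves the claim when $|S_1|\ge4$. If $|S_2|\ge4$, the claim for $T^{-1}$ gives a distance preserving map $TA\to A$, which forces $|S_1|\ge4$. So we are left with $|S_1|=|S_2|=3$. Both groups are then reflection groups of triangles in $\HH^2$, possibly with ideal vertices.

Each region cut out by three pairwise crossing lines is a compact triangle or contains a half-plane. A half-plane contains a deep set of chambers, since the limit set of $W_1$ is the whole circle. Hence $\alpha\cap\beta\cap\gamma$ is a compact triangle, and the chamber of $W_1$ is compact. The group $W_2$ is quasi-isometric to $W_1$, so it is not virtually free and its chamber is compact too. By Lemma \ref{triangle}, $\langle r_\alpha,r_\beta,r_\gamma\rangle$ is finite. Then the three lines have a common point, a contradiction.
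\end{proof}

\begin{Le}\label{glue}
If $A,A'\in\cA_1$ meet in a root $\alpha$, then $\varphi_A=\varphi_{A'}$ on $\alpha$.
\end{Le}

\begin{proof}
Both maps send $\alpha$ onto $TA\cap TA'$. So $\psi=\varphi_{A'}^{-1}\varphi_A$ is a graph automorphism of $\alpha$ with bounded displacement, and it preserves the set of chambers adjacent to $-\alpha$. The edges between $\alpha$ and $-\alpha$ have the form $\{x,r_\alpha x\}$. Hence $\psi$ extends to a graph automorphism of $A$ commuting with $r_\alpha$, again with bounded displacement. For every root $\beta$, the set $\psi(\beta)$ is a root, and neither $\beta\setminus\psi(\beta)$ nor $\psi(\beta)\setminus\beta$ is deep. By Proposition \ref{deep}, $\psi$ fixes every root. So it is the identity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fan}]
Let $x\in A\in\cA_1$ and $y=\varphi_A(x)$. Suppose $A'\in\cA_1$ also contains $x$, and apply Lemma \ref{chain} with $o=x$ and $R$ large. Lemma \ref{glue} gives $y=\varphi_{A_k}(x)\in TA_k$, and then $y\in TA'$ by \eqref{loc}. Together with the same argument for $T^{-1}$, this shows that
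$$x\in A'\iff y\in TA'\qquad\text{for all }A'\in\cA_1 .$$
This property determines $y$ from $x$, and $x$ from $y$. So the maps $\varphi_A$ fit together into a bijection $\varphi:\De_1\to\De_2$, and $TA=\varphi(A)$.

Let $\pi$ be a panel with gate $x$, and let $x',x''$ be two other chambers of $\pi$. By (F1) and (F2), there are $A\ni x'$ and $A'\ni x''$ in $\cA_1$ that meet in a root $\alpha\ni x$. Both $\varphi(x')$ and $\varphi(x'')$ lie in the unique panel of $\varphi(x)$ on the wall of $\alpha^*$. Thus $\varphi$ maps panels into panels. So does $\varphi^{-1}$, and $\varphi$ is a graph isomorphism.
\end{proof}

\section{When $W_1$, $W_2$ are indefinite}\label{indef}

In this section we combine the last two sections to obtain Theorem \ref{transfer}. We keep the notation of Section \ref{badsec}.

\subsection{Limits far from the bad panels}

Fix a nonprincipal ultrafilter $\omega$. Let $o_k\in\De_2$ be chambers such that the distance from $\bar f(o_k)$ to $N$ tends to infinity. Such sequences exist by Proposition \ref{few}. If $N=\emptyset$, any sequence will do.

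Let $\De_1^\omega$, $\De_2^\omega$ be the ultralimits of $(\De_1,\bar f(o_k))$ and $(\De_2,o_k)$. They are buildings with the same types and parameters as $\De_1$, $\De_2$. Let $\cA_i^\omega$ consist of the nonempty ultralimits of sequences of apartments through $c_i$. It is a fan, whose gates are the ultralimits of gates. The map $f$ induces a quasi-isometry $\De_1^\omega\to\De_2^\omega$. By \eqref{loc}, the formula $T^\omega(\lim_\omega Z_k)=\lim_\omega TZ_k$ defines a linear bijection between the spaces of ultralimits of cycles, and $T^\omega$ satisfies \eqref{loc}.

\begin{Le}\label{limit}
$T^\omega$ maps $\cA_1^\omega$ onto $\cA_2^\omega$.
\end{Le}

\begin{proof}
Let $A=\lim_\omega A_k\in\cA_1^\omega$ and $Z=T^\omega A$. We first show that $Z$ is a union of members of $\cA_2^\omega$. Fix a radius, and take $k$ so large that all panels within this radius of $o_k$ are good. For $y\in TA_k$ in this range, let $y\cdot s$ be the other chamber of $TA_k$ in the $s$-panel of $y$. One of the two is the gate, so
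\begin{equation}\label{equiv}
\delta(c_2,y\cdot s)=\delta(c_2,y)s .
\end{equation}

Let $Q$ be a finite $\{s,t\}$-residue in this range. Suppose two chambers of $TA_k\cap Q$ have the same Weyl distance from $c_2$. By \eqref{equiv}, one and the same word in $s,t$ moves both to $\proj_Qc_2$, so they coincide. In particular $y\cdot(st)^{m_{st}}=y$ on $TA_k\cap Q$.

In the limit we get an action of $W_2$ on $Z$. By (B1), the orbit of each $y=(y_k)\in Z$ is an apartment. By \eqref{equiv}, for each $R$ and $\omega$-almost all $k$, the set $\{c_2\}\cup\{y_k\cdot w:\ell(w)\le R\}$ is the image of a chart. So it lies in an apartment. A diagonal choice shows that the orbit of $y$ belongs to $\cA_2^\omega$.

Since $Z\ne\emptyset$, we can choose $A'\in\cA_2^\omega$ with $A'\subset Z$. By symmetry, $(T^\omega)^{-1}A'$ is a nonempty union of apartments. By \eqref{loc} it lies in a bounded neighborhood of $A$, so it equals $A$ by Corollary \ref{parallel}. Hence $T^\omega A=A'\in\cA_2^\omega$. The same argument applies to $(T^\omega)^{-1}$.
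\end{proof}

Proposition \ref{fan} now gives a graph isomorphism $\varphi^\omega:\De_1^\omega\to\De_2^\omega$ that induces $T^\omega$ on $\cA_1^\omega$. The function $a$ is determined by the sizes of the panels along minimal galleries. So \eqref{series} shows that $G_1=G_2$. We write $G$ for this function.

Say that $x\in\De_1$ and $y\in\De_2$ are \emph{matched} if
$$x\in A\iff y\in TA\qquad\text{and}\qquad y\in A'\iff x\in T^{-1}A'$$
for all apartments $A$ of $\De_1$ and $A'$ of $\De_2$. This notion does not involve the base chambers. By Lemma \ref{three}(3) and linearity, it suffices to check it for $A\ni c_1$ and $A'\ni c_2$. A chamber is matched with at most one chamber.

\begin{Le}\label{match}
There is $R$ such that, for every unmatched $y\in\De_2$, the chamber $\bar f(y)$ lies in the $R$-neighborhood of $N$.
\end{Le}

\begin{proof}
Otherwise we can take all the $o_k$ above to be unmatched. Let $o=(o_k)$ and $x=(x_k)=(\varphi^\omega)^{-1}(o)$. For $\omega$-almost all $k$, the same one of the two equivalences fails for $x_k$ and $o_k$. By symmetry, assume that the first fails, for an apartment $A_k\ni c_1$. Then $A=\lim_\omega A_k$ is empty or belongs to $\cA_1^\omega$, and exactly one of $x\in A$, $o\in T^\omega A$ holds. This contradicts $T^\omega A=\varphi^\omega(A)$.
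\end{proof}

\subsection{Proof of Theorem \ref{transfer}}

By Proposition \ref{few} and Lemma \ref{match}, there is a matched pair. So far the base chambers were arbitrary. From now on we take $c_1,c_2$ to be matched, and we define $u$, $N$ and the bad panels with respect to them. In particular $u(c_2)=1$. We estimate $\sum_yu(y)^{1+t}$ as $t\downarrow h$ in two ways.

If $y$ is matched with $x$, then $u(y)=a_1(x)$. So the matched chambers contribute at most $G(t)$. Let $N'$ be the neighborhood of $N$ given by Lemma \ref{match}. By \eqref{compare}, the other chambers contribute at most a constant times
$$\sum_{x\in N'}a_1(x)^{1+t}\le\sum_{x\in N'}a_1(x)^p\,2^{-(t-h)|x-c_1|}=o\Big(\frac1{t-h}\Big).$$
The last step is summation by parts, using that $N'$ is negligible. By Proposition \ref{flow}(1),
\begin{equation}\label{upper}
\sum_yu(y)^{1+t}\le(1+o(1))\,G(t).
\end{equation}

For $w\in W_2$ put $m(w)=\sum_{\delta(c_2,y)=w}u(y)$. Then $m(1)=1$. For an ascending edge $(w,ws)$, the difference $m(ws)-m(w)$ is the sum of $\varepsilon(\pi)$ over the $s$-panels whose gate is at Weyl distance $w$ from $c_2$. So $m$ is nondecreasing for $\le$. Suppose $\De_2$ has a bad panel. By \eqref{gap}, there are $v\in W_2$ and $\eta>0$ with $m(w)\ge1+\eta$ for all $w\ge v$. Jensen's inequality and Proposition \ref{flow}(1) give
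$$\sum_yu(y)^{1+t}\ge\sum_wq_w^{-t}m(w)^{1+t}\ge(1+\eta\kappa_v)\,G(t).$$
This contradicts \eqref{upper}. So $\De_2$ has no bad panel, and by symmetry neither has $\De_1$.

Lemma \ref{limit}, applied to a constant sequence, now shows that $T$ maps the apartments through $c_1$ onto the apartments through $c_2$. Proposition \ref{fan} gives a graph isomorphism uniformly close to $f$.

For uniqueness, let $\psi$ be a graph automorphism of $\De_1$ with bounded displacement, and let $A$ be an apartment. Then $\psi(A)$ is convex and meets each panel in zero or two chambers, so it is an apartment. By Corollary \ref{parallel}, $\psi(A)=A$. A chamber is determined by the apartments containing it, so $\psi$ is the identity. \qed

\section{The reducible case}\label{prod}

In this section we finish the proof of Theorem \ref{main} with the help of the splitting theorem of M.~Kapovich, B.~Kleiner and B.~Leeb.

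Two points of a geodesic space lie in the same \emph{leaf} if all paths between them contain one fixed arc joining them. Leaves are closed convex trees. A geodesic space has \emph{coarse type I} if, in each of its asymptotic cones, all leaves are geodesically complete and branch everywhere. It has \emph{coarse type II} if its asymptotic cones are thick irreducible Euclidean buildings of rank at least two with transitive affine Weyl group. Regular trees of valence at least three have coarse type I. Buildings of irreducible affine type and dimension at least two have coarse type II (\cite{KL}).

Theorem B of \cite{KKL} states the following. A quasi-isometry between finite products of geodesic spaces, each of coarse type I or II, is at finite distance from a product of quasi-isometries between the factors, after these are reordered.

\begin{Le}\label{typeI}
A building with indefinite Weyl group has coarse type I.
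\end{Le}

\begin{proof}
Take the roots $\alpha_i$ of Proposition \ref{sep}. Reflecting a gallery across $\alpha_0\setminus\alpha_1$ repeatedly in the walls $\partial\alpha_i$, we get a periodic quasi-geodesic gallery $\gamma$ in $W$, symmetric about $\partial\alpha_0$. Let $b_i\notin\alpha_i$ and $b_i'\in\alpha_{i+1}$ be the chambers of $\gamma$ just before and after the strip $\alpha_i\setminus\alpha_{i+1}$. Let $x\notin\alpha_i$ and $x'\in\alpha_{i+1}$. A wall separating $x$ from $b_i$ does not separate $x'$ from $b_i'$. Hence
\begin{equation}\label{bridge}
|x-b_i|\le|x-x'|+|b_i-b_i'| .
\end{equation}

Consider an asymptotic cone with scales $\lambda_k\to\infty$, and a line in it that is a limit of copies $\gamma_k$ of $\gamma$ in apartments $A_k$. Suppose a path joins two points of this line and misses a point $(z_k)$ between them, where $z_k\in\gamma_k$. Approximate the path by a broken geodesic. For some $\eta>0$ and almost all $k$, we get a gallery of length $O(\lambda_k)$ that avoids $B(z_k,2\eta\lambda_k)$ and joins chambers of $\gamma_k$ on opposite sides of $z_k$. The retraction onto $A_k$ centered at $z_k$ preserves distances from $z_k$, so we may assume that the gallery lies in $A_k$.

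This gallery crosses $\gtrsim\lambda_k$ strips $\alpha_i\setminus\alpha_{i+1}$ with $b_i\in B(z_k,\eta\lambda_k)$. It crosses one of them in a bounded number of steps. By \eqref{bridge}, it then passes at bounded distance from $b_i$, a contradiction. So the line lies in a leaf.

By Lemma \ref{three}(2), every chamber lies next to the common wall of three roots, any two of which form an apartment. Place a half of $\gamma$ in each, starting in the panel of this chamber, so that any two halves form a copy of $\gamma$. It follows that every point of the cone is the center of an infinite tripod in its leaf. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The nerve of a product is the join of the nerves of the factors. So every irreducible factor of $\De_1$ or $\De_2$ has type PM. It is a tree, a Euclidean building of dimension at least two, or a building with indefinite Weyl group. By Lemma \ref{typeI} and \cite{KKL}, the quasi-isometry is at finite distance from a product of quasi-isometries between factors. Corresponding factors have the same dimension by Lemma \ref{exist}, so none is a tree. They also have the same coarse type, since cones of type II have no cut points.

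On a factor with indefinite Weyl group, Lemma \ref{exist}, Theorem \ref{transfer} and Lemma \ref{types} give a unique isomorphism at finite distance. A quasi-isometry between thick irreducible Euclidean buildings of dimension at least two is at finite distance from a unique homothety (\cite{KW}), and by thickness this is an isomorphism. The product of these maps is the required isomorphism. It is unique, because an automorphism with bounded displacement preserves each factor and has bounded displacement on it.
\end{proof}

\section{Hyperbolic buildings}\label{cusp}

In this section we deduce Theorem \ref{hyp}. A normal polygon is determined by its cyclic sequence of angles (see \cite{X1}), so the Fuchsian case follows from Theorem \ref{main}. Assume now that the chambers have finite volume and dimension at least three. The Weyl groups are then indefinite.

Let $X$ be the realization of such a building $\De$. Cut off the cusps of the chamber along small horospheres. This gives a subspace $X^0$ whose complement is a disjoint union of convex horoballs. The \emph{depth} of a point is its distance from $X^0$. Vertical projection retracts $X$ onto $X^0$, and each closed horoball onto its boundary. It stretches paths of bounded depth by a bounded factor. Hence the metric that $X^0$ inherits from $X$ is coarsely equivalent to the gallery metric, and $X^0$ and its boundary horospheres are uniformly contractible.

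\begin{Le}
A quasi-isometry $F:X_1\to X_2$ induces a quasi-isometry $f:\De_1\to\De_2$ that has a transfer.
\end{Le}

\begin{proof}
Let $z\in X$ have large depth, and take an apartment through $z$. The cusp containing $z$ has a periodic family of parallel vertical walls. Take the geodesic from $z$ whose initial direction is horizontal and perpendicular to this family. In its first unit of length it crosses $k$ of these walls, at angles bounded away from zero, and $k\to\infty$ with the depth. Branch off into a new half-apartment at the $j$-th wall, and continue to a point $z_j$ at distance $\rho$ from $z$.

For $i<j$, the proof of Lemma \ref{three}(2) gives an apartment in which $z_i$ and $z_j$ are mirror images in the $i$-th wall. So for any sufficiently large fixed $\rho$, the ball $B(z,\rho)$ contains $k$ points at mutual distance at least $\rho$. On the other hand, a ball of fixed radius about a point of bounded depth contains only boundedly many $1$-separated points. Hence a set has bounded depth if and only if its image under $F$ does.

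So $F$ induces a coarse equivalence $f:\De_1\to\De_2$. It is a quasi-isometry, since both spaces are connected graphs. The deep parts of the horoballs are connected and far apart. Therefore $F$ matches the boundary horospheres of $X_1^0$ and $X_2^0$ bijectively, up to uniformly bounded Hausdorff distance. The chain maps and homotopies of Lemma \ref{exist} can thus be built for the pairs $(X_i^0,\partial X_i^0)$, starting on the horospheres. The top cells of $X_i^0$ correspond to chambers, and its cells of codimension one outside $\partial X_i^0$ correspond to panels. So the top locally finite homology of the pair is $\cZ(\De_i)$, and we get a transfer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
By Theorem \ref{transfer}, $f$ is at finite distance from a graph isomorphism $\varphi$. By Mostow--Prasad rigidity, each isomorphism $\tau_x$ in Lemma \ref{types} is realized by an isometry between the two polytopes. For adjacent $x,x'$, the isometry realizing $\tau_{x'}^{-1}\tau_x$ preserves one facet and each facet adjacent to it. Their normal vectors span Minkowski space, so this isometry is trivial. Thus $\tau_x$ is constant, and $\varphi$ is realized by an isometry $\Phi:X_1\to X_2$.

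The maps $F$ and $\Phi$ are at finite distance on $X_1^0$, so they agree on the sphere at infinity of every apartment. Every point of $X_1$ is the center of an ideal triangle in an apartment. By the stability of quasi-geodesics, $F$ and $\Phi$ are at finite distance on $X_1$.
\end{proof}

\section{Indefinite Coxeter groups}\label{proofs}

It remains to prove Propositions \ref{deep}, \ref{sep} and \ref{flow}. Throughout, $W$ is indefinite.

\subsection{Intersections of roots}

Identify roots with vectors in the geometric representation $V=\mathbb R^S$, with Tits form $\langle\cdot,\cdot\rangle$ and radical $V_0$. Two walls cross if and only if $|\langle\alpha,\beta\rangle|<1$. Every proper $W$-invariant subspace of $V$ lies in $V_0$. The second part of the next lemma is a form of the strong irreducibility in \cite{H}.

\begin{Le}\label{span}
\emph{(1)} The graph on the set of walls, in which two walls are joined if they do not cross, is connected.

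\emph{(2)} If $W'\subset W$ is a subgroup of finite index and $\beta$ is a root, then $W'\beta$ spans $V$.
\end{Le}

\begin{proof}
(1) Let $\Psi$ be the set of roots $\beta$ with $|\langle\beta,\beta'\rangle|>1$ for some root $\beta'$. If $\Psi$ were empty, $W$ would be bounded on $V/V_0$ and would preserve an inner product there. By irreducibility the Tits form would be a multiple of it, and $W$ would be finite or affine. So $\Psi\ne\emptyset$. Let $\Phi$ be the set of roots in a component of the graph that meets $\Psi$.

Let $\beta\in\Psi\cap\Phi$, with $\beta'$ as above. All roots of the infinite dihedral group generated by $r_\beta,r_{\beta'}$ lie in $\Phi$. They go to infinity along both isotropic directions of the plane spanned by $\beta,\beta'$. For a root $\gamma\notin\Phi$, the function $\langle\gamma,\cdot\rangle$ is bounded on them, so $\langle\gamma,\beta\rangle=0$.

Thus $r_\gamma$ fixes $\Psi\cap\Phi$ pointwise if $\gamma\notin\Phi$. If $\gamma\in\Phi$, then $r_\gamma$ preserves $\partial\gamma$, hence $\Phi$, hence $\Psi\cap\Phi$. So the span of $\Psi\cap\Phi$ is $W$-invariant and equals $V$. A root outside $\Phi$ would then lie in $V_0$, which is absurd.

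(2) Let $U$ be the span of $W'\beta$, let $\alpha\in U$ be a root, and let $\partial\gamma$ be another wall that does not cross $\partial\alpha$. Some positive power of $r_\alpha r_\gamma$ lies in $W'$. It moves $\alpha$ to a root other than $\pm\alpha$ in the plane of $\alpha$ and $\gamma$. Hence $\gamma\in U$. By (1), $U$ contains all roots.
\end{proof}

\begin{proof}[Proof of Proposition \ref{deep}]
Let $x\in\beta_1\cap\dots\cap\beta_k$ with $k<|S|$. The $\beta_i$ span a proper subspace $U\subset V$. Let $W'$ be the intersection of $W$ with the identity component of its Zariski closure. It has finite index, and it is not a finite union of proper Zariski closed subsets. By Lemma \ref{span}, $\{w\in W':w\gamma\in U\}$ is such a subset for every root $\gamma$. Only finitely many walls cut $B(1,R)$. So there is $w$ such that no wall with root in $U$ cuts $B(w,R)$.

The group generated by the $r_{\beta_i}$ preserves $U$. We may therefore replace $w$ by a point of its orbit under this group that is nearest to $x$. Then no $\partial\beta_i$ separates $w$ from $x$, and $B(w,R)\subset\bigcap_i\beta_i$.
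\end{proof}

\subsection{Strongly separated walls}

G.~Niblo and L.~Reeves \cite{NR} constructed a finite dimensional $\mathrm{CAT}(0)$ cube complex $Y$ with an action of $W$. Its half-spaces correspond to the roots, equivariantly and preserving inclusion. We use the following theorem of P.-E.~Caprace and M.~Sageev (\cite{CS}, Proposition 5.1). Suppose a finite dimensional unbounded $\mathrm{CAT}(0)$ cube complex is not a product, and its automorphism group acts essentially and without a fixed point at infinity. Then it has two disjoint hyperplanes such that no hyperplane crosses both. Here \emph{essentially} means that each half-space contains orbit points arbitrarily far from its boundary.

\begin{proof}[Proof of Proposition \ref{sep}]
By Lemma \ref{span}(1), $Y$ is not a product, and each hyperplane is disjoint from another one. The product of the two reflections shifts a doubly infinite nested family of hyperplanes containing both. So $Y$ is unbounded and $W$ acts essentially.

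Suppose $W$ fixes the end of a geodesic ray. Then the ray is at bounded distance from its image under each reflection, so it stays at bounded distance from each hyperplane. But the ray crosses infinitely many hyperplanes. Since $\dim Y<\infty$, infinitely many of them are pairwise disjoint, and the ray gets arbitrarily far from the first of these. So there is no fixed point at infinity.

The quoted theorem gives roots $\alpha_0\supsetneq\alpha_1$ such that no wall crosses both $\partial\alpha_0$ and $\partial\alpha_1$. A wall cutting both $-\alpha_0$ and $\alpha_1$ would cross both. The other $\alpha_i$ are obtained by repeated reflection.
\end{proof}

\subsection{A flow of critical size}

We follow S.~Patterson's method of letting $t$ decrease to $h$. The point is to bound the flow from below on every edge. For Fuchsian buildings, a related connectivity property of cone types is proved in \cite{GMP}.

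Let $*$ be the Demazure product on $W$ (see \cite{KM}). It is associative, $w*s$ is the longer of $w$ and $ws$, and $s*w$ is the longer of $w$ and $sw$. Multiplying letter by letter on the right shows that $w*v\ge w$ and $\ell(w*v)\le\ell(w)+\ell(v)$. Multiplying on the left shows that $w*v$ is a reduced product $w'v$, where $w'$ is given by a reduced subword of a reduced word for $w$.

\begin{Le}\label{neck}
There is $g\in W$ such that, whenever the products $ag$ and $gb$ are reduced, the following holds.
\begin{enumerate}
\item The product $agb$ is reduced.
\item If $v,v'\le agb$, $\ell(v)\le\ell(a)$ and $\ell(v')\ge\ell(ag)$, then $v\le v'$.
\end{enumerate}
\end{Le}

\begin{proof}
Translate the roots of Proposition \ref{sep} so that $1\notin\alpha_1$, and choose $g\in\alpha_6$. Given $a$ and $b$, put $\beta_i=a\alpha_i$. Concatenate minimal galleries from $1$ to $a$, from $a$ to $ag$, and from $ag$ to $agb$. The middle part crosses $\partial\beta_1,\dots,\partial\beta_6$. So the first part lies in $-\beta_1$ and the last part in $\beta_6$. A wall crossed twice would be crossed in the first and last parts, which Proposition \ref{sep} excludes. This proves (1).

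Choose $z\in\beta_3\setminus\beta_4$ on this gallery. Suppose $v\not\le z$. Then some wall separates $1$ from $v$, and $z$ from $agb$. It cuts $\beta_3$, so it does not cut $-\beta_2$, and hence $v\in\beta_2$. The $\ell(a)$ walls between $1$ and $a$ cut $-\beta_1$, so they do not cut $\beta_2$. They therefore separate $1$ from $v$, as does $\partial\beta_2$. This contradicts $\ell(v)\le\ell(a)$. So $v\le z$. The same argument from the other end of the gallery, with $\beta_4,\beta_5,\beta_6$, gives $z\le v'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flow}]
(1) The sums $Z_k(t)=\sum_{\ell(w)=k}q_w^{-t}$ satisfy $Z_{k+l}\le Z_kZ_l$. If $Z_k(h)<1$ for some $k$, then $Z_k(t)<1$, and so $G(t)<\infty$, for some $t<h$. Hence $Z_k(h)\ge1$ for all $k$. With $q=\max_sq_s$ we get
$$G(t)\ge\sum_kq^{-k(t-h)}\gtrsim\frac1{t-h}.$$
The map $v\mapsto w*v$ takes values $\ge w$, is at most $2^{\ell(w)}$-to-one, and satisfies $q_{w*v}\le q_wq_v$. This gives the second estimate.

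(2) For $h<t\le h+1$, choose $v\in W$ with probability $q_v^{-t}/G(t)$. Walk from $v$ to $1$, choosing at each step uniformly among the neighbors of smaller length. Let $\theta_t(w,ws)$ be the probability that the walk passes from $ws$ to $w$. Then
$$\theta_t(w,ws)\le\PP(v\ge w)\le q_w^{-t}.$$

For the lower bound, take $g$ from Lemma \ref{neck}. As $W$ is infinite, there is $w_1\ge ws$ of length $\ell(ws)+\ell(g)$. Write $w_1*g$ as a reduced product $ag$. Then
$$ws\le ag,\qquad\ell(ws)\le\ell(a),\qquad\ell(ag)\le\ell(ws)+2\ell(g).$$
In particular $q_a\lesssim q_w$. By Lemma \ref{neck}(1) and part (1),
$$\PP(v\ge ag)\ge\kappa_g\,q_a^{-t}\gtrsim q_w^{-t}.$$
If $v\ge ag$, let $v'$ be the chamber of length $\ell(ag)$ on the walk. By Lemma \ref{neck}(2), $v'\ge ws$. So from $v'$ the walk goes to $ws$ and then to $w$ with probability at least $|S|^{-2\ell(g)-1}$. Thus $\theta_t(w,ws)\asymp q_w^{-t}$, uniformly in $t$ and in the edge.

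Let $\theta$ be a pointwise limit of $\theta_t$ along a sequence $t\downarrow h$. At each $w$, the function $\theta_t$ satisfies the equation of a unit flow up to the error $\PP(v=w)\le1/G(t)$. This error tends to $0$, so $\theta$ has the required properties.
\end{proof}

\end{document}
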